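\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\B}{\mathcal B}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\I}{\mathcal I}
\newcommand{\ve}{\varepsilon}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\acts}{\curvearrowright}

\begin{document}
\title{Cartan Actions without Transitivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We remove the transitivity hypothesis from the Spatzier--Vinhage rigidity theorem. A totally Cartan action of $\R^k\times\Z^\ell$ is cone transitive unless, after a finite cover and a time change, it factors onto a non-transitive Anosov flow on a 3-manifold. Hence it is affine unless it has a non-Kronecker rank one factor up to time change. For $\Z^\ell$ we also remove the word ``totally'' and the time change, which proves the Katok--Spatzier conjecture for all Cartan $\Z^\ell$-actions. Examples show that neither can be removed in general.
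\end{abstract}
\maketitle

\section{Introduction}

Anosov flows can have wandering orbits \cite{FW}, and so can their products. Classification theorems for higher rank Anosov actions on arbitrary manifolds usually exclude such orbits by hypothesis, through an invariant measure of full support or a dense orbit. In this paper we study Cartan actions with no hypothesis of this kind.

We use the terminology of \cite{SV}. Manifolds carrying an action are closed and connected, and actions are $C^r$ with $r=2$ or $r=\infty$. A factor, time change or conjugacy is \emph{smooth} if it is $C^\infty$ when $r=\infty$, and $C^{1,\theta}$ for some $\theta>0$ when $r=2$.

\begin{definition}
An element of a locally free action $\R^k\times\Z^\ell\acts X$ is \emph{Anosov} if it is normally hyperbolic to the $\R^k$-orbits. The \emph{coarse Lyapunov foliations} are the minimal nontrivial intersections of stable foliations of Anosov elements. An action with an Anosov element is \emph{Cartan} if these foliations are one-dimensional, and \emph{totally Cartan} if in addition the Anosov elements are projectively dense. It is \emph{cone transitive} if some point has a dense orbit under an open cone whose closure, apart from $0$, consists of Anosov elements.
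\end{definition}

A \emph{rank one factor} is a submersion $X\to Y$ which is equivariant, through a surjective homomorphism, for a faithful locally free action on $Y$ of a compact extension of $\R$ or $\Z$. It is \emph{Kronecker} if $Y$ is a torus consisting of one orbit. The Katok--Spatzier conjecture \cite[Conjecture 1.7]{SV} predicts that higher rank Anosov actions without rank one factors are algebraic up to finite cover.

Rodriguez Hertz and Wang \cite{RHW} proved global rigidity for $\Z^\ell$-actions on nilmanifolds. On arbitrary manifolds there are results of Kalinin--Spatzier \cite{KSp}, Kalinin--Sadovskaya \cite{KSa} and Damjanovi\'c--Spatzier--Vinhage--Xu \cite{DSVX}, which require many Anosov elements and a good invariant measure. The conjecture is open for general $\Z^\ell$-actions (see \cite{DZ}). For $\R^2$ it was disproved by Vinhage \cite{V}, using time changes of products which are Cartan but not totally Cartan (see also \cite{MS}). Transitivity was deduced, rather than assumed, for actions of codimension one by Barbot and Maquera \cite{BM}. The result closest to ours is the following.

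\begin{theorem}[Spatzier--Vinhage {\cite[Theorem 1.9]{SV}}]\label{thm:SV}
Let $\R^k\times\Z^\ell\acts X$ be a cone transitive, totally Cartan action. If no finite cover has a smooth non-Kronecker rank one factor, then a finite cover is smoothly conjugate to an affine action.
\end{theorem}

Without transitivity, factors must be allowed to reparametrize orbits.

\begin{definition}
An \emph{Anosov orbit factor} of $\R^k\acts X$ is an Anosov flow $\phi$ on a closed 3-manifold $Y$ with a smooth submersion $\pi:X\to Y$ such that
\[ \pi(bx)=\phi_{\tau(b,x)}\pi(x),\]
where $\tau$ is a smooth cocycle and $\partial_t\tau(ta,x)>0$ for some $a\in\R^k$ and all $t,x$. For actions of $\R^k\times\Z^\ell$, orbit factors and time changes are those of the suspension.
\end{definition}

The cocycle $(b,x)\mapsto(\tau(b,x),b+\R a)\in\R\times\R^k/\R a$ is a diffeomorphism in $b$. It therefore defines a time change for which $\pi$ is a rank one factor.

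\begin{theorem}[Main Theorem]\label{thm:main}
Let $\R^k\times\Z^\ell\acts X$ be a totally Cartan action. Then exactly one of the following holds:
\begin{enumerate}
\item the action is cone transitive;
\item a finite cover has an Anosov orbit factor which is not transitive.
\end{enumerate}
In particular, if no smooth time change of a finite cover has a smooth non-Kronecker rank one factor, then a finite cover is smoothly conjugate to an affine action.
\end{theorem}

For discrete groups both extra hypotheses of Theorem \ref{thm:SV} can be dropped, and the conjecture holds in its original form.

\begin{theorem}[Rigidity of Cartan $\Z^\ell$-actions]\label{thm:Z}
Let $\Z^\ell\acts X$ be a Cartan action. Then its Anosov elements are transitive. After passing to a finite index subgroup and a finite cover, either the action is smoothly conjugate to an affine action, or it has a smooth rank one factor generated by an Anosov diffeomorphism of $\T^2$.
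\end{theorem}

Our last result shows that Theorem \ref{thm:main} needs both the time change and the word ``totally'', and that Theorem \ref{thm:Z} fails as soon as the group has one continuous direction.

\begin{theorem}[Optimality]\label{thm:ex}
There are $C^\infty$ actions of the following kinds, none of which has a finite cover conjugate to an affine action:
\begin{enumerate}
\item[(a)] a totally Cartan $\R^2$-action, no finite cover of which has a non-Kronecker $C^1$ rank one factor;
\item[(b)] a cone transitive Cartan action of $\R\times\Z$ with the same property;
\item[(c)] a Cartan $\R^2$-action which is not cone transitive, no finite cover of which has an Anosov orbit factor.
\end{enumerate}
\end{theorem}

We do not classify actions of kind (c). In both positive theorems the homogeneous structure is supplied by Theorem \ref{thm:SV}, and our work is to derive its hypotheses.

\section{Summary and structure of the paper}

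Part I introduces flows on a bundle of frames which commute with the action. They lead to a criterion for the existence of an orbit factor (Proposition \ref{prop:crit}) which uses neither transitivity nor density of Anosov elements. Part II contains the examples.

Part III treats totally Cartan actions. A counting argument shows that a basic set of maximal entropy is not discrete along any coarse Lyapunov foliation. If it is a proper subset, this produces a compact invariant submanifold lying over a non-transitive 3-flow. Such a flow has few transverse symmetries, and so it is a factor of the whole action, wandering part included.

Part IV treats $\Z^\ell$-actions, where Lyapunov hyperplanes may at first depend on the periodic orbit. We prove transitivity by constructing homoclinic points. We then show that leafwise measures of Gibbs states are continuous invariant functions of frames. If they are Lebesgue measures, the action is totally Cartan. Otherwise the criterion applies.

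\begin{center}
\begin{tabular}{|l|l|}\hline
Result & Proof\\ \hline\hline
Theorem \ref{thm:main} & Section \ref{sec:main}\\ \hline
Theorem \ref{thm:Z} & Section \ref{sec:Z}\\ \hline
Theorem \ref{thm:ex} & Section \ref{sec:ex}\\ \hline
\end{tabular}
\end{center}

\part*{Part I. Preliminaries and a Criterion for Factors}

\section{Dynamical foundations}

The suspension of a (totally) Cartan action is (totally) Cartan, and it is cone transitive exactly when the action is. So let $A=\R^k\acts X$ be a Cartan action with orbit foliation $\mathcal O$. By \cite[\S4.1]{SV},
\[ TX=T\mathcal O\oplus E_1\oplus\dots\oplus E_N,\]
where the $E_j$ are H\"older line bundles tangent to the coarse Lyapunov foliations $W^j$. Each Anosov element expands or contracts each $E_j$, and for $i\ne j$ some Anosov element expands $E_i$ and contracts $E_j$. Intersections of stable foliations are foliations with uniformly $C^r$ leaves, called \emph{common stable foliations}. We pass to a finite cover on which the $E_j$ are oriented. Let $e_j(x)$ be the positive unit vector of $E_j(x)$, and put $\beta_j(b,x)=\log\|b_*e_j(x)\|$.

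\subsection{Basic sets and paths}
A point is \emph{periodic} if its orbit is compact. By \cite[Theorem 4.16]{SV} and its proof, the closure of the periodic points is the nonwandering set of every Anosov one-parameter subgroup, and it is a finite disjoint union of closed invariant transitive sets, the \emph{basic sets}. Each basic set $\Lambda$ has local product structure for every Anosov $a$:
\[ W^u_{a,\mathrm{loc}}(x)\cap W^{cs}_{a,\mathrm{loc}}(y)\subset\Lambda\qquad\text{for nearby }x,y\in\Lambda.\]
As usual, this follows by applying the closing lemma \cite[Theorem 4.15]{SV} to the heteroclinic loop between two nearby periodic points. The action is cone transitive if and only if periodic points are dense (see \cite[Lemma 4.17]{SV} and \cite[Lemma 3.2]{V}), and then $X$ is the only basic set.

An \emph{$S$-path} is a finite concatenation of legs in leaves of $W^j$, $j\in S$.

\begin{lemma}\label{lem:short}
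Fix any order of $\mathcal O,W^1,\dots,W^N$. Two nearby points are joined by a short path with one leg in each foliation, in that order. For short paths of this type the distance between the endpoints is uniformly comparable to the longest leg. The same holds inside a common stable leaf, using the foliations tangent to it.
\end{lemma}

\begin{proof}
In a chart, the endpoint of the path with leg lengths $s$ is $Ls+o(|s|)$, uniformly, with $L$ an isomorphism. It depends continuously on $s$, so the Brouwer degree gives local surjectivity.
\end{proof}

\begin{lemma}\label{lem:min}
If periodic points are dense and $a$ is Anosov, then every nonempty closed invariant set $R$ saturated by $W^s_a$ equals $X$.
\end{lemma}

\begin{proof}
The local unstable leaf of a periodic point $p$ near $R$ meets $R$. Iterating backwards gives $p\in R$. So $R$ is open.
\end{proof}

\subsection{Frame flows}
Let $c:A\times X\to\R$ be a H\"older cocycle. For $a$ Anosov and $y\in W^s_a(x)$, put $F_c(x,y)=\lim_{t\to\infty}(c(ta,x)-c(ta,y))$. This is continuous on pairs at bounded leaf distance, additive along a leaf, and satisfies
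\begin{equation}\label{eq:F}
F_c(x,y)+c(b,y)=c(b,x)+F_c(bx,by).
\end{equation}
In particular it does not depend on the element $a$ used to contract the pair. The \emph{transport} of $\lambda e_j(x)$ to $y$ is $\lambda e^{F_{\beta_j}(x,y)}e_j(y)$.

By the normal form theorem \cite[Theorem 4.28]{SV}, each nonzero $v\in E_j(x)$ determines a diffeomorphism $\psi_v:\R\to W^j(x)$ with $\psi_v'(0)=v$. These maps are continuous in $v$ and locally uniformly smooth, and
\[ b\circ\psi_v=\psi_{b_*v},\qquad \psi_{\lambda v}(s)=\psi_v(\lambda s),\qquad \psi_{\psi_v'(s)}(t)=\psi_v(s+t).\]
Contracting the leaf shows that $\psi_v'(s)$ is the transport of $v$.

A \emph{frame} is a tuple $\xi=(x;v_1,\dots,v_N)$ of positive vectors $v_j\in E_j(x)$. Frames form an $A$-space $\B\cong X\times\R^N$. Let $e(x)$ be the unit frame. The flow $u^j_s$ transports the whole frame to $\psi_{v_j}(s)$, and the \emph{dilation} $D^j_t$ multiplies $v_j$ by $e^t$. All these flows commute with $A$, and
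\begin{equation}\label{eq:comm}
u^j_sD^j_t=D^j_tu^j_{e^ts},\qquad u^j_sD^l_t=D^l_tu^j_s\quad(l\neq j).
\end{equation}
A \emph{word} is a finite composition of time maps of these flows. Keeping only the vectors with index in a set $I$ gives a bundle $\B_I$, on which $A$ and the words with indices in $I$ act.

\begin{lemma}\label{lem:asym}
Let $\eta=w\xi$, where $\xi$ lies over $x$ and $w$ is a word in the $u^j$, $j\in S$. Suppose $\beta_j(b_n,x)$ tends to $-\infty$ for $j\in S$ and is bounded for $j\in I$. Then for every word $g$ with indices in $I$, the images of $b_ng\xi$ and $b_ng\eta$ in $\B_I$ stay in a compact set and are asymptotic.
\end{lemma}

\begin{proof}
We have $b_n\eta=wb_n\xi$, and the legs of this path have lengths tending to $0$. This is the case $g=\mathrm{id}$. The general case follows since $g$ is continuous on $\B_I$ and commutes with $b_n$.
\end{proof}

\subsection{Coordinates on unstable leaves}
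Let $a$ be Anosov, and let $1,\dots,q$ be the indices it expands. Suppose we are given pairwise independent functionals $\chi_1,\dots,\chi_q$ positive on $a$. Choose $b$ so that the numbers $\theta_j=\chi_j(b)/\chi_j(a)$ are distinct, and renumber so that they increase. This is a circular ordering in the sense of \cite{SV}. The elements $h_m=b-\theta_ma$ satisfy
\begin{equation}\label{eq:order}
\chi_m(h_m)=0,\qquad\chi_j(h_m)<0\quad(j<m).
\end{equation}
Let $\Psi_\xi(s_1,\dots,s_q)$ be the base point of $u^q_{s_q}\cdots u^1_{s_1}\xi$.

\begin{lemma}\label{lem:coord}
Suppose that for each $x$ in a dense set $X_*$ and each $m\le q$ there is a sequence $b_n$ with $\beta_m(b_n,x)$ bounded and $\beta_j(b_n,x)\to-\infty$ for $j<m$. Then every $\Psi_\xi:\R^q\to W^u_a(x)$ is a homeomorphism, and the sets $W^{(m)}(x)=\Psi_\xi(\R^m\times0)$ form an invariant topological foliation. Inside $W^{(m)}(x)$, the $W^{(m-1)}$-leaves are the level sets of $s_m$, and the $W^m$-leaves are the $s_m$-lines.
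\end{lemma}

\begin{proof}
The map $\Psi_\xi$ is onto by Lemma \ref{lem:short} and equivariance. Transport inside an unstable leaf does not depend on the path, so a word in $u^1,\dots,u^q$ fixes a frame once it returns to its base point. We claim:

$(*)$ If a word $w$ in $u^1,\dots,u^m$ fixes $\xi$, then the total time $\sigma$ of its $u^m$-letters is $0$.

First let $x\in X_*$. Along a subsequence the $m$th vector of $b_n\xi$ converges to some $v$, and the earlier ones tend to $0$. The base point of $wb_n\xi=b_n\xi$ then tends both to $\psi_v(\sigma)$ and to $\psi_v(0)$, so $\sigma=0$. In general take $\xi'$ over $X_*$ near $\xi$. Then $w\xi'$ is near $\xi'$ inside the unstable leaf, so $w\xi'=u^q_{s_q}\cdots u^1_{s_1}\xi'$ with $s$ small. Applying $(*)$ at $\xi'$ gives successively $s_q=\dots=s_{m+1}=0$ and $s_m=\sigma$. Letting $\xi'\to\xi$ proves $(*)$.

By $(*)$ and descending induction, $\Psi_\xi$ is injective, hence a homeomorphism by invariance of domain. In the same way, a word in $u^1,\dots,u^m$ ends at a point with $s_{m+1}=\dots=s_q=0$ and $s_m=\sigma$. This identifies $W^{(m)}(x)$ with the set of endpoints of $\{1,\dots,m\}$-paths and gives the last assertion. Foliation charts are obtained by starting from a center-stable plaque and moving along $W^q,\dots,W^1$ in turn.
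\end{proof}

\subsection{Compact central leaves}
For $p$ periodic, let $\chi^p_j$ be the linear functional equal to $\beta_j(\cdot,p)$ on $\Stab(p)$. Then $\beta_j(b,p)=\chi_j^p(b)+O(1)$, and no two of the $\chi^p_j$ are positively proportional. So the set $I(p,i)$ of $j$ with $\chi^p_j\in\R\chi^p_i$ is $\{i\}$ or a pair $\{i,i'\}$. In the second case each Anosov element expands exactly one of $E_i,E_{i'}$. Call $p$ \emph{$i$-rational} if $\chi^p_i(\Stab(p))$ is discrete. The next lemma adapts \cite[Propositions 9.3 and 9.6]{SV}.

\begin{lemma}\label{lem:leaf}
Let $p$ be $i$-rational, $I=I(p,i)$ and $H=\ker\chi^p_i$. Let $M$ be the set of endpoints of $I$-paths from $Ap$. Then $I=\{i,i'\}$, and $M$ is a compact $C^r$ submanifold tangent to $T\mathcal O\oplus E_i\oplus E_{i'}$, in which Lemma \ref{lem:short} holds. The group $H$ acts on $M$ through a free torus action. An Anosov element $a$ expanding $E_i$ generates an Anosov flow $\phi$ on the 3-manifold $Y=M/H$.
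\end{lemma}

\begin{proof}
The group $\Gamma=H\cap\Stab(p)$ is a lattice in $H$. For $b\in\Gamma$ the identity $b\xi=\prod_{j\notin I}D^j_{\chi^p_j(b)}\xi$ holds over $p$. By \eqref{eq:comm} and continuity it holds over $\overline M$.

Choose $b\in\Gamma$ with $\chi_j^p(b)\neq0$ for all $j\notin I$. By the implicit function theorem, near any $x\in\overline M$ the fixed set of $b$ lies in a $C^r$ submanifold of dimension $k+|I|$. The endpoints of short paths from $x$ along $\mathcal O$ and the $W^j$, $j\in I$, lie in $\overline M$. By the degree argument they fill a neighborhood of $x$ in this submanifold. So $\overline M$ is a connected submanifold, and it equals $M$. If $I=\{i\}$, then $a$ would expand its volume, which is impossible.

The torus $H/\Gamma$ acts on $\B_I|_M$. By compactness, an element fixing a point of $M$ fixes the frames over it. It commutes with the frame flows, so it fixes $p$. Thus the action is free. The last assertion is immediate.
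\end{proof}

In this situation we write $u,u',D,D'$ for $u^i,u^{i'},D^i,D^{i'}$ and put $\F=(\B_I|_M)/A$. Choose $H$-invariant norms on $E_i|_M$ and $E_{i'}|_M$, the first strictly expanded by $ta$ for all $t>0$. Let $e_Y(y)\in\F$ be the class of the resulting unit frames over $y\in Y$. Then $(y,t)\mapsto D'_te_Y(y)$ is a homeomorphism $Y\times\R\to\F$.

\section{A criterion for orbit factors}

\begin{proposition}\label{prop:crit}
Let $p$ be periodic with $I=I(p,i)=\{i,i'\}$. Let $\sim$ be a closed equivalence relation on $\B$ such that:
\begin{enumerate}
\item[(R1)] each class is invariant under $A$ and under $u^j,D^j$ for $j\notin I$;
\item[(R2)] the flows $u,u',D,D'$ map classes to classes;
\item[(R3)] no class contains a whole orbit of $u$ or of $u'$;
\item[(R4)] there are no convergent sequences $\xi_n,\eta_n$ with $D'_{t_n}\xi_n\sim\eta_n$ and $t_n\to-\infty$.
\end{enumerate}
Then $p$ is $i$-rational, the natural map $\F\to Z=\B/{\sim}$ is a finite covering, and $(Y,\phi)$ is an Anosov orbit factor of a finite cover of $X$.
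\end{proposition}

\begin{proof}
\emph{Step 1: local freeness.} We claim that if $\xi$ lies in a given compact set, $g=u_su'_{s'}D_tD'_{t'}$ has sufficiently small parameters and $g\xi\sim\xi$, then all four parameters vanish.

Let $\rho_T\xi$ be the frame over $(Ta)x$ whose vectors have the same lengths as those of $\xi$. It is a dilation of $(Ta)\xi$. So $g\xi\sim\xi$ implies $g_T\rho_T\xi\sim\rho_T\xi$, where $g_T$ has parameters
\[ (se^{\beta_i(Ta,x)},\ s'e^{\beta_{i'}(Ta,x)},\ t,\ t').\]
Take a sequence of counterexamples with parameters tending to $0$. If $s\ne0$ infinitely often, choose $T>0$ making the first parameter $\pm1$. A limit gives a frame $\eta$ with $u_1\eta\sim\eta$, hence $u_m\eta\sim\eta$ for all $m\in\Z$. Any limit point of $\rho_T\eta$ as $T\to-\infty$ then violates (R3). The case $s'\ne0$ is symmetric.

If $s=s'=0$ and $t\neq0$, the class of $u_1\xi$ is fixed by $u_1gu_{-1}=u_{1-e^{-t}}D_tD'_{t'}$, and we are back in the first case. The case $t'\ne0$ is symmetric. This proves the claim.

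For $b\in\Stab(p)$, the dilation $D_{\chi_i^p(b)}D'_{\chi^p_{i'}(b)}$ fixes the class of $e(p)$. By the claim, $p$ is $i$-rational.

\emph{Step 2: the covering.} By Lemma \ref{lem:short} and (R1), every frame near $\xi$ is equivalent to $g\xi$ for a small $g$ as above. With (R2), this shows that $\B\to Z$ and $\F\to Z$ are open. Since $\sim$ is closed, $Z$ is Hausdorff, and it is connected and locally compact. Nearby points of $\F$ differ by a small $g$, so $\F\to Z$ is locally injective by Step 1. It is proper by (R4), which by symmetry also excludes $t_n\to+\infty$. Hence it is a finite covering.

Replace $X$ by a finite cover on which $\B\to Z$ lifts to a map $\Theta:\B\to\F$. By uniqueness of path lifting, $\Theta$ is invariant under the groups in (R1) and commutes with $u,u',D,D'$. Let $\pi(x)$ be the $Y$-coordinate of $\Theta(e(x))$. Since
\[ \Theta(e(bx))=D_{-\beta_i(b,x)}D'_{-\beta_{i'}(b,x)}\Theta(e(x)),\]
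we have $\pi(bx)=\phi_{\tau(b,x)}\pi(x)$, where $\tau(b,x)$ is the time that $\phi$ needs to expand $E_i$ at $\pi(x)$ by $e^{\beta_i(b,x)}$. This is a continuous cocycle, and $\tau(Ta,\cdot)\to\infty$ uniformly.

\emph{Step 3: smoothing.} On small open sets $V_\alpha$ write $\pi(x)=\phi_{f_\alpha(x)}\pi_\alpha(x)$, where $\pi_\alpha$ takes values in a local cross-section and $f_\alpha$ is continuous. The map $\pi_\alpha$ is constant on plaques of $\mathcal O$ and of $W^j$, $j\notin I$. On a plaque of $W^i$ or $W^{i'}$ it sends $\psi_v(s)$ to the projection of $\psi_w(s)$, for a vector $w$ over $M$ depending continuously on $v$. So it is uniformly smooth along $\mathcal O$ and every $W^j$.

Journ\'e's theorem \cite{J} says that a map which is uniformly $C^{m,\theta}$ along two transverse foliations with uniformly $C^{m,\theta}$ leaves is $C^{m,\theta}$. Each common stable foliation of dimension above one is split by an Anosov element into two transverse ones. Applying the theorem repeatedly, and finally to $\mathcal O$, $W^s_a$ and $W^u_a$, shows that $\pi_\alpha$ is smooth. Its derivative is injective on $E_i\oplus E_{i'}$.

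The differences $f_\alpha-f_{\alpha'}$ are transit times between cross-sections, so they are smooth. Glue the $f_\alpha$ into a function $f$ by a smooth partition of unity. Then $\pi_1(x)=\phi_{-f(x)}\pi(x)$ is smooth, as is its cocycle $\tau_1$, and $\tau_1(Ta,\cdot)>0$ for large $T$. Finally move $\pi_1(x)$ along the flow by time $T^{-1}\int_0^T\tau_1(ta,x)\,dt$. The new cocycle has derivative $\tau_1(Ta,x)/T>0$ in the direction $a$, and the new map is the required submersion.
\end{proof}

\part*{Part II. Examples}

\section{Proof of Theorem \ref{thm:ex}}\label{sec:ex}

\subsection{Time changes of products}
We use Vinhage's construction \cite{V}. Let $\phi^1,\phi^2$ be Anosov flows on 3-manifolds $Y_1,Y_2$, and let $f_l\in C^\infty(Y_l)$. For small $\ve>0$ there is an $\R^2$-action on $Y_1\times Y_2$ in which the element
\begin{equation}\label{eq:tc}
\Big(s+\ve\int_0^tf_2(\phi^2_\sigma y_2)\,d\sigma,\ \ t+\ve\int_0^sf_1(\phi^1_\sigma y_1)\,d\sigma\Big)
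\end{equation}
takes $(y_1,y_2)$ to $(\phi^1_sy_1,\phi^2_ty_2)$. The elements $(\pm1,\pm1)$ are Anosov, so the action is Cartan.

Suppose a finite cover has a non-Kronecker $C^1$ rank one factor $\pi$. Some line $H\subset\R^2$ acts on the factor through a compact group. The factor is not one orbit, so at each periodic point $p$ the map $d\pi$ is nonzero on some $E_j$. Hence
\begin{equation}\label{eq:wall}
\text{for each periodic $p$ there is $j$ with }H=\ker\chi^p_j.
\end{equation}

(a) Let $\phi^1=\phi^2=\phi$ be non-transitive \cite{FW}. Take a small flow box to which no orbit returns. In it take a quadrilateral of alternating strong stable and unstable legs, closed up by a flow leg. Let $z$ be the corner opposite the flow leg. Let $f_1=f_2=f\geq0$ be a bump function at $z$ whose support misses the orbits of the other corners. The integrals in \eqref{eq:tc} are bounded, so the action is totally Cartan, with the axes as Lyapunov hyperplanes. It has wandering open sets, whereas affine actions preserve a volume.

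Given $\pi$ as above, \eqref{eq:wall} lets us assume that $H=0\times\R$. As $H$ acts equicontinuously on the factor, $\pi$ is constant on its stable and unstable leaves. Take $y_1$ periodic. Over the orbit of $y_1$, the group $H$ acts as the extension of $\phi^2$ by the cocycle generated by $-\ve f$. So following the quadrilateral along stable leaves, unstable leaves and an orbit of $H$ leads from a point $x$ to $(\delta,0)x$, where $\delta=\pm\ve\int_\R f(\phi_tz)\,dt\ne0$. Shrinking the quadrilateral gives an interval of $\delta$ with $\pi((\delta,0)x)\in H\pi(x)$. This contradicts local freeness of the factor.

(b) Let $\phi^1$ be the geodesic flow of a hyperbolic surface, and let $\vartheta_1:Y_1\to\T$ represent a primitive cohomology class of the surface. Let $f_1$ be the derivative of $\vartheta_1$ along $\phi^1$. Let $\phi^2$ be the suspension of a hyperbolic toral automorphism, with projection $\vartheta_2:Y_2\to\T$. The averages $\bar f_1(\gamma_1)$ over closed orbits are not all equal, and we choose $f_2$ with the same property.

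Take $\ve=1/n$. Then $(s,t)$ translates $\vartheta_1+n\vartheta_2$ by $nt$. So the action is the suspension of a Cartan action of $\R\times\frac1n\Z$, and its periodic points are dense. On $\gamma_1\times\gamma_2$ the two lines $\ker\chi_j^p$ are spanned by $(1,\ve\bar f_1(\gamma_1))$ and $(\ve\bar f_2(\gamma_2),1)$. They vary independently. So no finite cover is affine, and \eqref{eq:wall} is impossible. Non-Kronecker factors pass to suspensions \cite[\S4.9]{SV}, which proves (b).

\subsection{An induced action}
For (c) we induce from a parabolic subgroup, a construction studied by Stuck \cite{St}. Let $X_0$ be the suspension of the $\Z^2$-action on $\T^3$ by the totally positive units of a totally real cubic field. Its exponents $\chi_1,\chi_2,\chi_3$ are injective on $\Z^2$. Translations in the first eigendirection, together with a line transverse to $H=\ker\chi_1$, give a locally free action on $X_0$ of the triangular group $Q\subset G=PSL(2,\R)$. It commutes with $H$.

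Then $G\times H$ acts locally freely on $X=G\times_QX_0$. Restrict to $\{g_t\}\times H\cong\R^2$, with $g_t$ diagonal. The normal bundle to the orbits contains the two horocycle line bundles, with quotient the sum of the line bundles induced from $E_2$ and $E_3$. Fix $h\in H\setminus0$ and a small $t\neq0$. Each of $(g_{\pm t},\pm h)$ uniformly expands or contracts each of these four bundles, so it is Anosov. These elements distinguish the four bundles, so the action is Cartan. It covers the north--south flow on $G/Q$, so it has wandering open sets.

An Anosov orbit factor maps each compact orbit $Ap$ to a closed orbit, on whose normal bundle $\Stab(p)$ acts through powers of the return map. So $p$ is $j$-rational for some $j$. But in the invariant fiber $X_0\subset X$ the exponents are $\pm\chi_1,\chi_2,\chi_3$, and each has dense image on every finite index subgroup of $\Z^2$. This proves (c).\qed

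\part*{Part III. Totally Cartan Actions}

\section{Basic sets of maximal entropy}

Throughout Part III the action is totally Cartan. We use \cite[Lemmas 4.7 and 5.4]{SV}, which build on \cite{KSp} and assume no transitivity. They give functionals $\chi_j$ such that $b$ contracts $E_j$ when $\chi_j(b)<0$, and
\begin{equation}\label{eq:bdd}
\beta_j\text{ is bounded on }\ker\chi_j\times X.
\end{equation}

\begin{lemma}\label{lem:lip}
There is $K$ with the following property. If $w$ is the transport of $v\in E_j$ along a path contracted by some $h\in\ker\chi_j$, then $\psi_v(s)\mapsto\psi_w(s)$ is $K$-bi-Lipschitz on the whole leaf.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:asym}, $\psi_v'(s)$ and $\psi_w'(s)$ are asymptotic under $nh$. By \eqref{eq:bdd} their lengths are uniformly comparable.
\end{proof}

Call a basic set $\Lambda$ \emph{$i$-discrete} if there is $\ve>0$ with $\Lambda\cap W^i_\ve(x)=\{x\}$ for all $x\in\Lambda$.

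\begin{proposition}\label{prop:entropy}
If $\Lambda$ is $i$-discrete and $a$ is Anosov, then $h_{\rm top}(a|_\Lambda)<h_{\rm top}(a)$.
\end{proposition}

\begin{proof}
Replacing $a$ by $-a$ if necessary, assume that $a$ expands $E_i$. Order the expanded indices as in \eqref{eq:order}. Lemma \ref{lem:coord} applies with $b_n=nh_m$, and by Lemma \ref{lem:lip} the $W^{(m-1)}$-holonomies between $W^m$-leaves are $K$-bi-Lipschitz. Some Anosov element near $h_m$ expands $W^m$ and contracts $W^{(m-1)}$. So $\Lambda$ has local product structure for these two foliations inside $W^{(m)}$.

Let $d_T$ be the unstable leaf metric pulled back by $Ta$, and let $L_j(x,\rho)$ be the $d_T$-length of $W^j_\rho(x)$. Take $\rho$ small and then $T$ so large that these lengths exceed $1$. Lemma \ref{lem:lip}, used before and after applying $Ta$, gives
\begin{equation}\label{eq:L}
L_j(z,\rho)\le KL_j(x,K\rho)\qquad(z\in W^m(x),\ j<m).
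\end{equation}
We prove two statements by induction on $m$. The constants $C$ do not depend on $x,\rho,T$.
\begin{enumerate}
\item[(A)] For every $x$, the ball $W^{(m)}_{C\rho}(x)$ contains at least $C^{-1}\prod_{j\le m}L_j(x,\rho)$ points which are $C^{-1}$-separated for $d_T$.
\item[(B)] For $x\in\Lambda$, the set $\Lambda\cap W^{(m)}_\rho(x)$ is covered by $C\prod_{j\le m,\,j\ne i}L_j(x,C\rho)$ sets of $d_T$-diameter at most $C$.
\end{enumerate}

For (A), take points $z\in W^m_\rho(x)$ spaced at $d_T$-length $1$. The leaves $W^{(m-1)}(z)$ are $C^{-1}$-separated for $d_T$. Otherwise two of their images under $Ta$ would be joined by a $W^m$-leg shorter than $1/K$, contradicting the bi-Lipschitz bound. Now use (A) at each $z$ with radius $K\rho$, and \eqref{eq:L}.

For (B), project $\Lambda\cap W^{(m)}_\rho(x)$ along $W^{(m-1)}$ into $\Lambda\cap W^m_{C\rho}(x)$. If $m=i$ the image is $\{x\}$, and (B) for $m-1$ applies directly. Otherwise the image has a subset of at most $L_m(x,C\rho)+1$ points $z$ which is $1$-dense for $d_T$-length. By the product structure, each point of $\Lambda\cap W^{(m)}_\rho(x)$ is within $d_T$-distance $K$ of some $\Lambda\cap W^{(m-1)}_{C\rho}(z)$. Use (B) at each $z$, and \eqref{eq:L}.

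Take $m=q$. Center-stable plaques stay small under forward iteration, and $\Lambda$ has local product structure. So (B) bounds $h_{\rm top}(a|_\Lambda)$ above by the exponential growth rate of $\sup_x\prod_{j\ne i}L_j(x,C\rho)$. Statement (A) bounds $h_{\rm top}(a)$ below by that of $\sup_x\prod_jL_j(x,C\rho)$. The extra factor $L_i$ grows exponentially, uniformly in $x$.
\end{proof}

\begin{proposition}\label{prop:nontr}
If periodic points are not dense, then for some $i$ there is an $i$-rational point $p$ whose flow $(Y,\phi)$ is not transitive.
\end{proposition}

\begin{proof}
Fix an Anosov $a$. Entropy is carried by the nonwandering set, so some basic set $\Lambda$ has $h_{\rm top}(a|_\Lambda)=h_{\rm top}(a)$. As $\Lambda\ne X$, it fails to be saturated by some $W^i$.

Choose Anosov elements $a_1,\dots,a_m$ whose unstable bundles intersect in $E_i$. For nearby $x,y\in\Lambda$ put $y_0=y$ and $y_l=W^u_{a_l,\rm loc}(x)\cap W^{cs}_{a_l,\rm loc}(y_{l-1})$. By Lemma \ref{lem:short} and induction, $y_l$ lies in the local common unstable leaf of $a_1,\dots,a_l$ through $x$. So $\varpi(x,y)=y_m$ is a point of $\Lambda\cap W^i_{\rm loc}(x)$. It is continuous in $(x,y)$, and it equals $y$ when $y\in W^i_{\rm loc}(x)$.

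Let $\Lambda^\circ$ be the set of $x\in\Lambda$ which are interior to $\Lambda\cap W^i(x)$ in the leaf. It is invariant. It is also open in $\Lambda$: for $x'$ near $x$, the map $\varpi(x',\cdot)$ sends an arc around $x$ to a connected set with points on both sides of $x'$. If $\Lambda^\circ$ were nonempty, its periodic points would be dense in $\Lambda$. Their whole $W^i$-leaves lie in $\Lambda$, by expansion, so $\Lambda$ would be saturated. Hence $\Lambda^\circ=\emptyset$.

By Proposition \ref{prop:entropy} there are distinct nearby $x,y\in\Lambda$ on one local $W^i$-leaf. For $p\in\Lambda$ periodic and near $x$, we get $\varpi(p,y)\neq p$. If $p$ were not $i$-rational, the $\Stab(p)$-orbit of this point would be dense in a half-leaf, contradicting $\Lambda^\circ=\emptyset$. If $\phi$ were transitive, periodic points would be dense in the connected set $M$. Then $M\subset\Lambda$, which is the same contradiction.
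\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Let $p,i$ be as in Proposition \ref{prop:nontr}, and keep the notation of Lemma \ref{lem:leaf}. The orbit space $P=\widetilde M/A$ of the lifted flow on $\widetilde Y$ is a plane, in which $W^i$ and $W^{i'}$ induce transverse foliations \cite{B,Fe}. We use Barbot's theorem \cite{B}: if one of their leaf spaces is Hausdorff, the flow is transitive.

\subsection{Symmetries of a non-transitive flow}
Let $\widetilde\F\cong\widetilde Y\times\R$ be the universal cover of $\F$. Its quotient by $D,D'$ is $P$. Let $\G$ be the group of homeomorphisms of $\widetilde\F$ commuting with $u,u',D,D'$. It contains the deck group, and it acts on $P$ preserving both oriented foliations.

Words in the four flows act transitively on $\widetilde\F$, and nearby points differ by a small word with four letters. So if $\xi_n\to\xi$ and $\gamma_n\xi_n\to\eta$ with $\gamma_n\in\G$, then $\gamma_n(g\xi)\to g\eta$ for every word $g$. The same holds for the inverses, so $g\xi\mapsto g\eta$ is an element of $\G$. Thus the orbit relation of $\G$ is closed, and $\widetilde\F/\G$ is Hausdorff.

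\begin{lemma}\label{lem:sym}
The orbit relation of $\G$ satisfies (R3) and (R4).
\end{lemma}

\begin{proof}
For (R3) it suffices by symmetry to treat $u$. The set of $\xi$ with $u_\R\xi\subset\G\xi$ is closed and dilation invariant. So it defines a closed, $\G$-invariant, $W^i$-saturated set $R\subset P$. Each $W^i$-leaf in $R$ lies in one $\G$-orbit. Suppose $R\neq\emptyset$.

If $R=P$, the orbits of $\G$ on the leaf space of $W^{i'}$ are open, so there is only one. A foliation of the plane has at most countably many non-separated leaves, so here it has none. This contradicts Barbot's theorem.

If $R\ne P$, regard $R$ as a closed invariant subset of $Y$. Some point of $R$ is an endpoint of an open $W^{i'}$-segment missing $R$, say on its positive side. Let $R_+$ be the set of points of $R$ whose open positive $W^{i'}$-half-leaf misses $R$. Since $R$ is a union of surfaces transverse to $W^{i'}$, a limit of open $W^{i'}$-segments missing $R$ also misses $R$. So $R_+$ is closed, and expanding our segment by the flow shows that it is nonempty.

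The lift of $R_+$ is $\G$-invariant, so $R_+$ is a union of weak unstable leaves. By its definition it meets each small product box in at most one plaque. It is therefore a compact surface whose area is expanded by the flow, which is absurd.

For (R4), suppose $\eta_n\in\G D'_{t_n}\xi_n$ with $\xi_n,\eta_n$ convergent and $t_n\to-\infty$. By \eqref{eq:comm}, applying a fixed word gives sequences of the same kind. So we may prescribe $\lim\eta_n$. The basins of the attractors of $\phi$ have open dense union, and likewise for repellers. Choose $\lim\eta_n$ over a point lying in a basin of each kind.

For large $n$ there are bounded $s_n,s_n'$ such that $u_{s_n}\eta_n$ lies over the repeller and $u'_{s'_n}\eta_n$ over the attractor. These two sets are disjoint, because $\phi$ is not transitive. They are saturated by $W^{i'}$ and $W^i$ respectively. So in $P$ the $W^{i'}$-leaf of $u_{s_n}\eta_n$ misses the $W^i$-leaf of $u'_{s_n'}\eta_n$. Applying $\G$, the $W^{i'}$-leaf of $u_{s_n}\xi_n$ misses the $W^i$-leaf of $u'_{s'_ne^{t_n}}\xi_n$. Since $s'_ne^{t_n}\to0$, this contradicts transversality.
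\end{proof}

\subsection{Spreading the model over $X$}
We use holonomies between central leaves, as in \cite[\S10]{SV}. Choose $h\in H$ with $\chi_j(h)\ne0$ for $j\notin I$. Unless $X=M$, in which case there is only one leaf, $h$ is partially hyperbolic with center bundle $T\mathcal O\oplus E_i\oplus E_{i'}$. By \eqref{eq:bdd} all its iterates have uniformly bounded derivative on this bundle. In this situation the center, center-stable and center-unstable bundles are uniquely integrable \cite[Theorem 7.5, Corollary 7.6]{HHU}. The center leaves contain the $A$-orbits and the leaves of $W^i$ and $W^{i'}$, and $M$ is one of them.

Let $y\in W^s_h(x)$. Any family of center paths of bounded length starting at $x$ can be slid along stable leaves to start at $y$. Indeed, a large multiple of $h$ brings $y$ close to $x$ and keeps the lengths bounded. This gives an $A$-equivariant homeomorphism between the universal covers of the two center leaves, which we lift to $\B_I$ by transport.

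The lift commutes with the dilations. It also commutes with $u$ and $u'$. Corresponding frames remain asymptotic under $h$ after these flows are applied, by Lemma \ref{lem:asym}, and asymptotic frames are related by stable transport, by \eqref{eq:bdd}. The same construction works for $y\in W^u_h(x)$.

Any two points of $X$ are joined by a path. So for every center leaf, the space of $I$-frames over its universal cover, modulo $A$, is isomorphic to $\widetilde\F$ together with the four flows. The isomorphism is unique up to $\G$. We obtain a map
\[ \Pi:\B\to\widetilde\F/\G\]
which commutes with the four flows and is invariant under the groups in (R1). If $\xi_n\to\xi$, then Lemma \ref{lem:short} gives $\Pi(\xi_n)=g_n\Pi(\xi)$ with four-letter words $g_n\to\mathrm{id}$. So $\Pi$ is continuous, and it sends convergent sequences to images of convergent sequences in $\widetilde\F$. By Lemma \ref{lem:sym}, its fibers form a closed relation satisfying (R1)--(R4).

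\begin{proof}[Proof of Theorem \ref{thm:main}]
Suspend, and orient the $E_j$. If (1) fails, Propositions \ref{prop:nontr} and \ref{prop:crit}, with the relation just constructed, give (2). If (1) holds, closed orbits are dense in every Anosov orbit factor of a finite cover, so (2) fails. The hypothesis of the last assertion excludes (2), and then Theorem \ref{thm:SV} applies.
\end{proof}

\part*{Part IV. Cartan Actions of $\Z^\ell$}

\section{Transitivity}

Throughout Part IV, $X\to\T^\ell$ is the suspension of a Cartan action $\Z^\ell\acts X_0$, not assumed totally Cartan. Each connected finite cover of $X$ is the suspension of a finite index subgroup acting on a finite cover of $X_0$. So we may still assume that the $E_j$ are oriented.

\begin{lemma}\label{lem:torus}
If $p$ is $i$-rational, then $\phi$ is the constant roof suspension of a transitive Anosov diffeomorphism of $\T^2$, and $H^1(\T^\ell;\R)\to H^1(M;\R)$ is onto.
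\end{lemma}

\begin{proof}
The fibers of $M\to\T^\ell$ are closed surfaces carrying an Anosov diffeomorphism. By Franks and Newhouse \cite{Fr,N}, their components are tori, on which a power of it is conjugate to a hyperbolic automorphism. So the fiber has no invariant first cohomology. Also $Y$ maps equivariantly to the circle $\T^\ell/H$. The assertions follow.
\end{proof}

\begin{proposition}\label{prop:trans}
Periodic points are dense in $X$.
\end{proposition}

\begin{proof}
It suffices to show that a basic set $\Lambda$ contains $W^i(p)$ for every $i$ and every periodic $p\in\Lambda\cap X_0$. If $p$ is $i$-rational, then $M\subset\Lambda$ by Lemma \ref{lem:torus}. So write $\Gamma=\Stab(p)$, $\chi_j=\chi^p_j$, $I=I(p,i)$, and assume that $\chi_i(\Gamma)$ is dense in $\R$. We work inside $X_0$.

\emph{Step 1: the central leaf.} Choose $h\in\ker\chi_i$ with $\chi_j(h)\ne0$ for $j\notin I$, and let $J^\pm=\{j:\pm\chi_j(h)>0\}$. For $n\in\Z$ choose $b_n\in\Gamma$ at bounded distance from $nh$, with $b_0=0$. Let $S$ be the set of endpoints of $I$-paths from $p$. An element $b\in\Gamma$ acts on paths from $p$ by multiplying the time of each $u^j$-letter by $e^{\chi_j(b)}$. So \eqref{eq:F} gives
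\[ \beta_j(b_n,y)=n\chi_j(h)+O_y(1)\qquad(y\in S).\]

Suppose $b_nz$ stays very close to $b_ny$ for $n$ in an interval. Join the two points at one such time by a path as in Lemma \ref{lem:short}. Its images remain short throughout the interval, because the steps $b_{n+1}-b_n$ are bounded and the legs are controlled by the distance between the endpoints. The length of the $j$th leg is then comparable to a fixed multiple of $e^{\beta_j(b_n,y)}$. Hence, for $y\in S$:
\begin{enumerate}
\item[(i)] if $d(b_ny,b_nz)\to0$ as $n\to\pm\infty$, then $z$ is joined to $y$ by a $J^\mp$-path;
\item[(ii)] if $\varrho(y,z)=\sup_nd(b_ny,b_nz)$ is below a fixed constant, then $z$ is joined to $y$ by a short path with one leg for each index of $I$, in either order.
\end{enumerate}

Suppose $I=\{i,i'\}$. The endpoint of $u'_{s'}u_se(y)$ is $\varrho$-continuous in $(s,s')$, and it is locally injective by transversality. With (ii), this makes $(S,\varrho)$ a connected surface with transverse foliations $W^i,W^{i'}$. Let $P$ be its universal cover, a plane, with $\Gamma$ acting so as to fix a lift of $p$. In $P$ each leaf separates, and leaves of different foliations meet at most once. If $I=\{i\}$, let $P=W^i(p)$, read $W^{i'}$-leaves as points, and skip Step 2. Fix an Anosov element $a\in\Gamma$ expanding $E_i$.

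\emph{Step 2: in $P$, every $W^i$-leaf meets $W^{i'}(p)$, and every $W^{i'}$-leaf meets $W^i(p)$.} Let $V$ be the union of the $W^i$-leaves meeting $W^{i'}(p)$, and define $V'$ symmetrically. These sets are open, connected and $\Gamma$-invariant. Each leaf $L\subset\partial V$ bounds an open half-plane missing $V$, and these half-planes are disjoint. As $\chi_i(b)\to0$, the element $b\in\Gamma$ tends pointwise to the identity of $P$. So it preserves $L$ when $|\chi_i(b)|$ is small. Such elements generate $\Gamma$, since $\chi_i(\Gamma)$ is dense.

Thus $a$ preserves and expands $L$, and fixes a point $p'\in L$. Since $p'\in\overline V$, some $W^i$-leaf $L_0$ meets both $W^{i'}(p')$ and $W^{i'}(p)$. The leaves $(na)L_0$ accumulate on all of $L$ and on all of $W^i(p)$. A $W^{i'}$-leaf meeting both $L$ and $W^i(p)$ would therefore meet $(na)L_0$ twice, which is impossible. So $V'$ misses $\partial V$, and $V'\subset V$. By symmetry $V=V'$. This set is saturated by both foliations, so it is $P$.

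\emph{Step 3: a homoclinic point.} For a frame $\eta$ over $P$, let $\sigma(\eta)$ be the time for which $u_{-\sigma(\eta)}\eta$ lies over $W^{i'}(p)$. It is continuous. Fix a half-leaf of $W^i(p)$, say the positive one, and a point $x_0$ in it. For $x_n=(na)x_0$ we have $\sigma(e(x_n))\to+\infty$.

Pass to a subsequence along which $x_n$ converges in $X_0$. Fix a large $m$, and take $n$ much larger. Join $x_m$ to $x_n$ by a short path whose legs lie first in $I$, then in $J^-$, then in $J^+$. Transporting $e(x_m)$ gives frames $\eta_1,\zeta,\eta_2$ at the ends of the three stages. View $\eta_1$ and $\eta_2$ over $P$, near $e(x_m)$ and $e(x_n)$ respectively. Then $\sigma(\eta_2)>\sigma(\eta_1)$.

By Step 2 there is $g=u'_{s'}u_{-\sigma(\eta_1)}$ such that $g\eta_1$ lies over a point $y_1\in W^{i'}(p)$ and $g\eta_2$ lies over a point $y_2$ of the open positive half of $W^i(p)$. Let $z$ be the base point of $g\zeta$. By Lemma \ref{lem:asym}, $b_nz$ is asymptotic to $b_ny_1$ as $n\to+\infty$, and to $b_ny_2$ as $n\to-\infty$. By (i), $z$ is joined to $p$ by a $(J^-\cup\{i'\})$-path and by a $(J^+\cup\{i\})$-path.

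Choose $b\in\Gamma$ with $\chi_j(b)$ negative on the first index set and positive on the second. Then $p$ is a hyperbolic fixed point of $b$, whose invariant manifolds contain all such paths. So $z$ is a transverse homoclinic point. By the Birkhoff--Smale theorem it is a limit of hyperbolic periodic points of $b$ whose orbits approach $p$.

Each of these has finite $\Z^\ell$-orbit. Indeed, the orbit closure consists of fixed points of one power of $b$ with the same eigenvalues, and such points are isolated. So these points eventually lie in $\Lambda$, and $z\in\Lambda$. The limit points of $b_ny_2$ as $n\to-\infty$ then lie in $\Lambda$ and in the open half-leaf. Since $\chi_i(\Gamma)$ is dense, $\Lambda$ contains the whole half-leaf.
\end{proof}

\section{Leafwise measures of Gibbs states}

Fix an Anosov element $a$, expanding the indices $1,\dots,q$, and a H\"older cocycle $c$. The next construction is a weighted form of that of Margulis \cite{M}; compare \cite{CPZ}. For leafwise measures we refer to \cite{EL}.

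\begin{lemma}\label{lem:gibbs}
There are an ergodic $A$-invariant probability $\mu$ of full support and a functional $\lambda$ such that the leafwise measures of $\mu$ on $W^u_a$ have a fully supported version $\mu_x$, continuous in $x\in X$, with
\begin{equation}\label{eq:scale}
\mu_{bx}(bE)=e^{c(b,x)+\lambda(b)}\mu_x(E).
\end{equation}
\end{lemma}

\begin{proof}
Consider families $m$ of Radon measures on the transversals to $W^s_a$ for which each holonomy $x\mapsto y$ has Jacobian $e^{F_c(x,y)}$. They correspond to the finite measures on $X$ whose conditionals on stable plaques are proportional to $e^{F_c(x,\cdot)}\mathrm{vol}$. So they form a cone with compact convex base.

The cone is nonzero by Plante's argument \cite{P}. A stable ball of radius $R$ is contracted to unit size in time $O(\log R)$, so its mass for $e^{F_c(x,\cdot)}\mathrm{vol}$ grows at most polynomially. Along suitable radii the boundary layers have negligible mass, and we take a normalized weak limit.

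The group $A$ acts linearly on the cone by $(T_bm)(E)=\int_{bE}e^{-c(b,(-b)y)}dm(y)$. Apply the Schauder--Tychonoff theorem successively to a dense sequence of $b$, each time inside the previous eigencone. This gives $m\neq0$ with $T_bm=e^{\lambda(b)}m$ for all $b$. On a center-unstable plaque with coordinates $(b,y)\mapsto by$ we then have $dm=e^{c(b,y)+\lambda(b)}db\,dm^u(y)$. This defines measures $m^u$ on unstable leaves whose center-stable holonomies have continuous positive Jacobians. They have full support by Lemma \ref{lem:min}. Put $\mu_x=e^{-F_c(x,\cdot)}m^u$. Then \eqref{eq:scale} follows from \eqref{eq:F}.

Let $m',\lambda'$ be obtained in the same way from $-c$ and $-a$. In foliation boxes put $\mu=\int\mu_z\,dm'(z)$, which does not depend on the transversal. Each $b$ multiplies $\mu$ by $e^{(\lambda+\lambda')(b)}$. As $\mu$ is finite, it is invariant. Locally it is equivalent to the product $m^u\times m'$. So by the Hopf argument $A$-invariant functions are locally constant, and $\mu$ is ergodic.
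\end{proof}

Let $\chi_j(b)=\int\beta_j(b,\cdot)\,d\mu$. For each $b$, the limit of $\beta_j(nb,x)/n$ is $A$-invariant, so it equals $\chi_j(b)$ almost everywhere. No two $\chi_j$ are positively proportional, so we may order $1,\dots,q$ as in \eqref{eq:order}. For almost every $x$ there are integers $k_n=o(n)$ for which $b_n=nh_m+k_na$ keeps $\beta_m(b_n,x)$ bounded. Then $\beta_j(b_n,x)\to-\infty$ for $j<m$, and Lemma \ref{lem:coord} applies.

Fix a continuous bump function $\omega\ge0$ on $\R$ with $\omega(0)>0$, and normalize measures on $\R$ by $\int\omega=1$. The following proof combines the product lemma of Einsiedler and Katok \cite{EK} with the synchronization idea of \cite{KKRH}.

\begin{proposition}\label{prop:prod}
There are continuous $A$-invariant maps $\nu_j=\nu_j^c$ from $\B_{\{j\}}$ to fully supported Radon measures on $\R$ such that, for every frame $\xi$,
\[ (\Psi_\xi^{-1})_*\mu_x\ \text{ is proportional to }\ \nu_1(v_1)\times\dots\times\nu_q(v_q).\]
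Up to scalars, $(\psi_v)_*\nu_j(v)$ depends only on the leaf of $W^j$.
\end{proposition}

\begin{proof}
Define $\nu_m(v)$ almost everywhere as the leafwise measure of $\mu$ on $W^m$ in the coordinate $\psi_v$. It is an invariant measurable function on the compact space $\B_{\{m\}}/\Z a$, which carries the finite $A$-invariant measure induced by $\mu\times d\log\|v\|$. On a conull set, $\nu_m(u^m_sv)$ is the normalized translate of $\nu_m(v)$. Lusin's theorem gives increasing compact subsets $K_l$ of this set on which $\nu_m$ is continuous. By the ergodic theorem, almost every forward $h_m$-orbit spends more than half its time in some $K_l$.

Let $v$ and $u^m_sw$ be two such typical points, where $w$ is the transport of $v$ inside a $W^{(m-1)}$-leaf. By Lemma \ref{lem:asym}, with the $b_n$ above, the $h_m$-orbits of $v$ and $w$ are asymptotic in the quotient. Along a sequence of times, the orbits of $v$ and $u^m_sw$ both lie in one $K_l$ and converge there to points $v_0$ and $u^m_sv_0$. So $\nu_m(u^m_sw)$ is the normalized translate of $\nu_m(v)$.

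Therefore the leafwise measure on $W^{(m)}(x)\cong W^{(m-1)}(x)\times\R$ has the same conditional $\nu_m(v)$ on almost every line. It is a product, and by Lemma \ref{lem:coord} its other factor is the leafwise measure on $W^{(m-1)}(x)$. Induction gives the product formula almost everywhere.

The left side of that formula is continuous in $\xi$, product measures form a closed set, and $\mu$ has full support. So the formula holds everywhere, with continuous, fully supported factors. The last assertion holds for almost every $v$ and a dense set of points of its leaf, and hence everywhere.
\end{proof}

Let $G(x)=\int\prod_j\omega(s_j)\,d(\Psi_{e(x)}^{-1})_*\mu_x$. It is continuous and positive. By \eqref{eq:scale},
\[ G(bx)=e^{c(b,x)+\lambda(b)}G(x)\prod_{j\le q}\int\omega(e^{\beta_j(b,x)}s)\,d\nu^c_j(e_j(x)).\]
Comparing with the same identity for the zero cocycle gives a functional $\lambda_0$ with
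\begin{equation}\label{eq:dec}
c(b,x)=\lambda_0(b)+\sum_{j\le q}n_j\big(\beta_j(b,x),e_j(x)\big)+O(1),\qquad
n_j(t,v)=\log\frac{\int\omega(e^ts)\,d\nu^0_j(v)}{\int\omega(e^ts)\,d\nu^c_j(v)}.
\end{equation}
Each $n_j$ is continuous and $A$-invariant, and $n_j(t+t',v)=n_j(t,v)+n_j(t',e^{-t}v)$.

\section{Proof of Theorem \ref{thm:Z}}\label{sec:Z}

Let $\I_I$ be the space of continuous $A$-invariant functions on $\B_I$, viewed as functions on $\B$. Write $\I_i=\I_{\{i\}}$. Its members are bounded, since $\B_{\{i\}}/\Z a$ is compact. Call $i$ \emph{rigid} if all members of $\I_i$ are $u^i$-invariant.

If $j$ is rigid, then $\nu_j^c(v)$ is proportional to its translates, so it is a multiple of $e^{\kappa(v)s}ds$. Here $\kappa\in\I_j$ and $\kappa(e^tv)=e^t\kappa(v)$, which forces $\kappa=0$. Thus
\begin{equation}\label{eq:rigid}
n_j=0\quad\text{for rigid }j.
\end{equation}

\begin{lemma}\label{lem:nonrigid}
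If $i$ is not rigid, then Proposition \ref{prop:crit} applies to some $p$ and $I=\{i,i'\}$, with $\xi\sim\eta$ meaning that $\Phi(\xi)=\Phi(\eta)$ for all $\Phi\in\I_I$.
\end{lemma}

\begin{proof}
We first show:

$(\dagger)$ If all members of $\I_i$ are $u^j$-invariant for every $j\ne i$, then $i$ is rigid.

Indeed, the affine group generated by $u^i,D^i$ then acts transitively on the compact Hausdorff quotient of $\B$ defined by $\I_i$. A closed subgroup of the affine group which does not contain all translations lies in a one-parameter subgroup, and so is not cocompact. Hence $u^i$ acts trivially on the quotient.

There are finitely many possibilities for $I(p,i)$. So one value $I$ occurs on a somewhere dense invariant set of periodic points, which is dense by transitivity. For such $p$ and $j\notin I$, choose $h\in\ker\chi^p_i$ with $\chi^p_j(h)<0$. By Lemma \ref{lem:asym}, members of $\I_I$ are constant on the $u^j$-orbits of frames over $p$. By density they are $u^j$-invariant. So $(\dagger)$ gives $I=\{i,i'\}$, and (R1) holds. The relation is closed, and (R2) holds because the four flows preserve $\I_I$.

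Consider the frames $\xi$ such that every $\Phi\in\I_i$ is constant on the $u'$-orbit of $\xi$. They form a closed union of classes, invariant under $u'$ and under dilations. Its projection to $X$ is saturated by the stable foliation of an Anosov element expanding $E_i$. By Lemma \ref{lem:min} and $(\dagger)$ it is empty. The analogous set for $u$ is empty by Lemma \ref{lem:min}, since $i$ is not rigid. This gives (R3).

Sequences as in (R4) would give $\Phi(u'_s\eta_n)=\Phi(u'_{se^{t_n}}\xi_n)\to\Phi(\lim\xi_n)$ for all $s$ and all $\Phi\in\I_i$. Then $\lim\eta_n$ would lie in the first of these empty sets.
\end{proof}

It remains to remove the time change. Call a cocycle \emph{almost linear} if it differs from a linear functional by a bounded function. The \emph{winding cocycle} of a continuous map to $\R^m/\Delta$, with $\Delta$ discrete, records its displacement along the orbit segment from $x$ to $bx$.

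\begin{lemma}\label{lem:wind}
The winding cocycle $c$ of a $C^1$ map $X\to\T$ is almost linear.
\end{lemma}

\begin{proof}
By \eqref{eq:dec} and \eqref{eq:rigid}, it suffices to show that $n_i$ is bounded for each non-rigid $i\le q$. Let $M$ be the compact leaf given by Lemma \ref{lem:nonrigid}. By Lemma \ref{lem:torus}, all winding cocycles on $M$ are almost linear. In particular $c|_M$ is.

Let $j\le q$ be another non-rigid index, with partner $j'$ and quotient space $Z_j$. Then $\{j,j'\}$ and $\{i,i'\}$ are disjoint. Indeed $i',j'>q$, and if $i'=j'$ then no Anosov element would distinguish $E_i$ from $E_j$. By (R1), the image of $\B|_M$ in $Z_j$ is therefore one orbit of $D^j,D^{j'}$. Its stabilizer $\Delta\subset\R^2$ is discrete, by Step 1 of Proposition \ref{prop:crit}.

The resulting map $M\to\R^2/\Delta$, $x\mapsto[e(x)]$, is continuous by Lemma \ref{lem:short}. Its winding cocycle is $-(\beta_j,\beta_{j'})$. So $\beta_j|_M$ is almost linear. A periodic point of $M$ gives an element of $\Delta$ with nonzero first coordinate. So over $M$ the cocycle $n_j$ lives on one periodic orbit of $D^j$, and $n_j(t,v)=\kappa t+O(1)$ for a constant $\kappa$. Hence the $j$th term of \eqref{eq:dec} is almost linear on $M$.

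It follows that $n_i(\beta_i(b,x),e_i(x))=\lambda_1(b)+O(1)$ on $M$, with $\lambda_1$ linear. Suppose $\lambda_1(a)>0$. Then $n_i(t,v)\to\infty$ as $t\to\infty$, locally uniformly in $v$ over $M$. By the last assertion of Proposition \ref{prop:prod},
\[ \int\omega(e^t(s-s_0))\,d\nu_i^c(v)(s)=o\Big(\int\omega(e^t(s-s_0))\,d\nu^0_i(v)(s)\Big)\]
uniformly for $s_0\in[0,1]$. Multiplying by $e^t$ and integrating in $s_0$ gives $\nu^c_i(v)((0,1))=0$, contrary to full support. The case $\lambda_1(a)<0$ is symmetric.

So $\lambda_1(a)=0$. Since $\beta_i(\R a,x)=\R$, the cocycle $n_i$ is bounded over $M$. Every frame is equivalent to one over $M$, so $n_i$ is bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Z}]
By Proposition \ref{prop:trans}, each Anosov element has dense periodic points on the connected manifold $X_0$. So it is transitive, and the action is cone transitive.

Suppose some finite cover of $X$ has a non-rigid index. By Lemma \ref{lem:nonrigid}, after a further finite cover there is an Anosov orbit factor $\pi:X\to Y$. By Lemma \ref{lem:torus}, its cocycle $\tau$ is a multiple of the winding cocycle of $X\to Y\to\T$. By Lemma \ref{lem:wind}, $\tau-\lambda$ is bounded for some functional $\lambda$.

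The Liv\v sic theorem for cone transitive Anosov actions \cite[Theorem 2.3]{MS} says that a smooth cocycle vanishing on all periods is a smooth coboundary. So $\tau(b,x)-\lambda(b)=f(x)-f(bx)$ with $f$ smooth. Then $\pi'(x)=\phi_{f(x)}\pi(x)$ is a smooth submersion with $\pi'(bx)=\phi_{\lambda(b)}\pi'(x)$. Its composition with $Y\to\T$ is constant on stable and unstable leaves, hence on $X_0$. So $\pi'|_{X_0}$ is a rank one factor onto an Anosov diffeomorphism of $\T^2$.

Otherwise all indices are rigid on all finite covers. By \eqref{eq:dec} and \eqref{eq:rigid}, every H\"older cocycle on every finite cover is almost linear. Applied to the $\beta_j$, this shows that the action is totally Cartan.

Now consider a smooth rank one factor of a finite cover of $X$, with group $\R\times C$ and $C$ compact. Each $C$-invariant $C^1$ function on the factor generates a H\"older cocycle, so it has the same average on all compact orbits. Hence the factor has only one compact orbit. As periodic points are dense, the factor is Kronecker. Non-Kronecker factors pass to suspensions \cite[\S4.9]{SV}, so no finite cover of $\Z^\ell\acts X_0$ has one. Theorem \ref{thm:SV} completes the proof.
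\end{proof}

\end{document}
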